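\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,bm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wri}{\operatorname{wr}}

\begin{document}

\title[Cobordism maps without buildings]{Cobordism maps in embedded contact homology without buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

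\begin{abstract}
Let $(X,\lambda)$ be an exact symplectic cobordism between contact $3$-manifolds and let $L>0$. We show that, after a $C^1$-small change of the two contact forms, the mod $2$ count of holomorphic currents with ECH index $0$ is a chain map in action less than $L$. The map involves no buildings or asymptotic restrictions, and the proof uses no obstruction bundle. Rooney stated a theorem of this kind for a different normal form, with a correction term that counts buildings. We prove his statement when the cobordism has no exceptional plane, and we give a star-shaped domain in $\C^2$ for which both of its assertions fail.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper concerns a problem raised by Hutchings \cite[Section 5.5]{H3}: to define the map on embedded contact homology (ECH) induced by an exact symplectic cobordism $(X,\lambda)$ from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ through a count of holomorphic curves. Rooney \cite{R} proposed a solution. After a $C^1$-small perturbation that makes all Reeb orbits of action less than $L$ hyperbolic, he defines a map
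\[
\Phi_{\mathbf c}\colon ECC^L(Y_+,\lambda_+,J_+)\to ECC^L(Y_-,\lambda_-,J_-)
\]
over $\Z/2\Z$ by counting curves in the completion $\widehat X$ and certain two-level buildings. His main theorem \cite[Theorem 1.5.3]{R} asserts that $\Phi_{\mathbf c}$ is a chain map and does not depend on the auxiliary data $\mathbf c$.

We do not reprove that statement as it stands, because it is false; see Theorem~\ref{thm:counter}. We prove instead that a different $C^1$-small perturbation at the positive end makes the buildings unnecessary, for every exact cobordism. The same proof gives Rooney's statement whenever $\widehat X$ has no exceptional plane. See Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

Cobordism maps on ECH were defined by Hutchings--Taubes \cite{HT3} using Seiberg--Witten theory. Hutchings \cite{H4} observed that elliptic orbits whose rotation number is small and of the right sign do not give rise to negative ECH index, and our Section~\ref{sec:index} follows his argument. The closest precedents for our theorem are due to Gerig \cite{G}, for cobordisms coming from near-symplectic manifolds, and Chen \cite{C}, for periodic Floer homology and Lefschetz fibrations. Both arrange such rotation numbers and then rely on the obstruction bundle gluing of \cite{HT1,HT2}. We replace that gluing by a linear problem. For this we view a curve as a section of a symmetric product, as Donaldson--Smith do \cite{DS}, and we match boundary values across a neck, as Kronheimer--Mrowka do \cite{KM}.

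Section~\ref{sec:background} lists the facts that we quote. Sections~\ref{sec:index} through~\ref{sec:map} prove the chain map theorem, Section~\ref{sec:counter} gives the counterexample, and Appendix~\ref{sec:perturb} constructs the perturbations. No result of \cite{R} is used. The rest of this section gives the statements, ending with the definition of the map.

\subsection{Normal forms}

We write $\cA$ for the action of a Reeb orbit or orbit set.

\begin{defn}
\label{defn:linear}
An embedded Reeb orbit $\gamma$ with action $c<L$ is \textbf{linear} if it is the core of a solid torus $N_\gamma$, with coordinates $t\in[0,1]$ and $w=x+iy$, on which $\lambda=H\,dt+\eta$ and one of the following holds:
\begin{enumerate}
\item $H=c-\epsilon xy$ with $\epsilon>0$ small, $\eta=2x\,dy+y\,dx$, and $(1,w)\sim(0,\pm w)$;
\item $H=c+\pi\epsilon|w|^2$ with $0<\epsilon<c/L$, $\eta=\frac12(x\,dy-y\,dx)$, and $(1,w)\sim(0,w)$.
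\end{enumerate}
In case (1) the orbit is positive or negative hyperbolic, according to the sign. In case (2) it is elliptic with rotation number $-\epsilon$.

A contact form is \textbf{$L$-linear} if all embedded orbits of action less than $L$ are linear. It is \textbf{$L$-supersimple} if moreover none of them is elliptic, and \textbf{$L$-reduced} if none of them is negative hyperbolic.
\end{defn}

\begin{prop}
\label{prop:perturb}
Let $\lambda$ be a contact form on a closed $3$-manifold and let $L>0$. There are functions $f$, arbitrarily $C^1$-close to $1$, such that $f\lambda$ is $L$-reduced. The same holds with ``$L$-supersimple'' in place of ``$L$-reduced''.
\end{prop}

The second assertion is due to Colin--Ghiggini--Honda \cite{CGH} and Bao--Honda \cite{BH1}, and the first is a variant of it. Multiplying $\lambda_\pm$ by such a function amounts to moving $\partial X$ slightly inside $\widehat X$. Thus assuming that $\lambda_+$ is $L$-reduced costs no more generality than assuming, as in \cite{R}, that it is $L$-supersimple.

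\subsection{The count of ECH buildings}
\label{subsec:rooney}

Suppose that $\lambda_\pm$ are $L$-supersimple. The map $\Phi_{\mathbf c}$ of \cite[Definitions 1.5.1 and 1.5.2]{R} counts curves in $\widehat X$ with $I=\ind=0$, together with \textbf{ECH buildings} $(u_0,[u])$. Here $u_0$ lies in $\widehat X$, and $u$ lies in $\R\times Y_+$ and is taken up to translation. The negative ends of $u$ agree with the positive ends of $u_0$ except at one or more negative hyperbolic orbits, of multiplicities $m_i\ge3$. At those orbits $u$ has the partition $(3,1,\ldots,1)$ and $u_0$ has the partition $(1,\ldots,1)$. One requires that
\[
\ind(u_0)=0,\qquad \ind(u)=\sum_i(2m_i-4),\qquad I(u)=-I(u_0)=\sum_i\binom{m_i}{2},
\]
and that some translate of $u$ have prescribed leading asymptotic coefficients at those ends. The \textbf{asymptotic restriction} $\mathbf c$ gives the prescribed values, one vector for each list of multiplicities.

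\begin{thm}
\label{thm:counter}
There are a number $L$ and a star-shaped domain $X\subset\C^2$ with $L$-supersimple boundary such that the following hold for generic $J$.
\begin{enumerate}
\item There is no $\mathbf c$ for which $\Phi_{\mathbf c}$ is a chain map.
\item There are generic admissible $\mathbf c$ and $\mathbf c'$, differing only in the value prescribed for multiplicity $3$, with $\Phi_{\mathbf c}\ne\Phi_{\mathbf c'}$.
\item For these restrictions, $(\Phi_{\mathbf c}-\Phi_{\mathbf c'})\circ\partial\ne0$.
\end{enumerate}
\end{thm}

Here $Y_-$ is empty. For a non-empty $Y_-$, add a disjoint cobordism with no Reeb orbits of action less than $L$.

Part (1) comes from the absence of multiplicity $2$ in the definition, although \cite[Section 8.2]{R} discusses that case. Parts (2) and (3) show that adding terms for multiplicity $2$ rescues neither assertion. No relation between the vectors for different multiplicities is imposed in \cite{R}. Part (3) uses this freedom, but the dependence on $\mathbf c$ in part (2) does not.

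\subsection{Degenerations and gluing}

The curves responsible for negative ECH index are the following.

\begin{defn}
An \textbf{exceptional plane} is a simple $J$-holomorphic plane in $\widehat X$ with Fredholm index $0$ that is asymptotic to a hyperbolic orbit, possibly multiply covered, of action less than $L/2$.
\end{defn}

The orbit has odd Conley--Zehnder index, so there are no exceptional planes when $\lambda_+$ is $L$-reduced. In their absence, a one-dimensional family of currents can only break into two transversely cut out levels, with branched covers of trivial cylinders over elliptic orbits between them. Near such an orbit, the symmetric functions of the strands of a curve satisfy a non-degenerate linear equation wherever the branch points are. Gluing therefore reduces to the inverse function theorem.

\subsection{Definition of the chain map}

Let $\cM^k_X(\bm\alpha,\bm\beta)$ denote the set of $J$-holomorphic currents in $\widehat X$ from $\bm\alpha$ to $\bm\beta$ with ECH index $k$. The empty current is allowed.

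\begin{defn}
For a generator $\bm\alpha$ of $ECC^L(Y_+,\lambda_+,J_+)$, set
\[
\Phi(\bm\alpha)=\sum_{\bm\beta}\#_2\cM^0_X(\bm\alpha,\bm\beta)\cdot\bm\beta,
\]
where $\bm\beta$ runs over the generators of $ECC^L(Y_-,\lambda_-,J_-)$.
\end{defn}

\begin{thm}
\label{thm:main}
Let $\lambda_+$ be $L$-linear, let $\lambda_-$ be $L$-supersimple, and let $J$ be a generic $L$-simple almost complex structure on $\widehat X$. If there is no exceptional plane, then $\Phi$ is well defined and $\partial\circ\Phi=\Phi\circ\partial$.
\end{thm}

\begin{cor}
\label{cor:main}
\begin{enumerate}
\item For every exact cobordism and every $L$, the map $\Phi$ is a chain map after a $C^1$-small perturbation of $\lambda_\pm$.
\item If $\lambda_\pm$ are $L$-supersimple and there is no exceptional plane, then $\Phi_{\mathbf c}=\Phi$. In particular, $\Phi_{\mathbf c}$ is a chain map and is independent of $\mathbf c$.
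\end{enumerate}
\end{cor}

When exceptional planes are present, we do not construct a map on the complex of the $L$-supersimple form $\lambda_+$ itself. As in \cite{R}, independence of $J$ and agreement with the map of \cite{HT3} are not addressed.

\section{Background}
\label{sec:background}

This section fixes conventions. All orbit sets have action less than $L$. A \textbf{generator} is an orbit set in which each hyperbolic orbit has multiplicity $1$. A \textbf{current} is a finite sum $\sum d_aC_a$ of distinct, connected, simple curves with positive integer weights. A \textbf{connector} is a connected, possibly branched cover of a trivial cylinder. By exactness, every non-constant curve has a positive end.

\subsection{Almost complex structures}
\label{subsec:J}

We use the almost complex structures of Bao--Honda \cite{BH1,BH2}, as does \cite{R}. On $\R\times Y$, such a $J$ is $\R$-invariant, sends $\partial_s$ to a positive multiple of the Reeb field, and preserves a plane field on $Y$ on which it is tamed by $d\lambda$. It is \textbf{$L$-simple} if $J\partial_s=\partial_t-i\nabla H$ and $J\partial_x=\partial_y$ on each $\R\times N_\gamma$. On $\widehat X$, we require $J$ to be tame and to agree with $L$-simple structures $J_\pm$ on the ends.

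A graph $w(s,t)$ over a cover of $\R\times\gamma$ is then holomorphic if and only if
\begin{equation}
\label{eqn:floer}
\partial_sw=-i\partial_tw+\nabla H(w).
\end{equation}
The right side is a linear, self-adjoint, invertible operator applied to $w$.

\subsection{Holomorphic curves}

Let $\tau$ be a trivialization of the contact structure over the orbits. The two indices are
\[
\ind=-\chi+2c_\tau+\mu_\tau,\qquad I=c_\tau+Q_\tau+\mu^I_\tau .
\]
Here $\mu_\tau$ is the sum of the Conley--Zehnder indices of the ends, and an orbit $\gamma$ of total multiplicity $m$ contributes $\sum_{k=1}^m\mu_\tau(\gamma^k)$ to $\mu^I_\tau$. We write $\wri_\tau$ and $\ell_\tau$ for the writhe and linking number of asymptotic braids. In all four of these quantities, negative ends count with a minus sign. We quote the following facts, for generic $J$.

\begin{enumerate}
\item[(F1)] Simple curves are regular \cite{D,BH1}. So they have $\ind\ge0$ in $\widehat X$, and the non-trivial ones have $\ind\ge1$ in a symplectization. For arbitrary $J$, a connected immersed curve of genus $g$ with $n_0$ ends of even Conley--Zehnder index is regular if $\ind>2g-2+n_0$ \cite{W1}.

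\item[(F2)] A sequence of curves with fixed ends and fixed Fredholm index has a subsequence converging to a building. Indeed, only finitely many relative homology classes occur \cite[Lemma 5.11]{H3}, so $\chi$ is bounded and \cite{BEHWZ,BH1} apply. Both indices are additive over the levels, except that nodes and constant components, if present, make a positive total contribution to $\ind$.

\item[(F3)] For simple curves $C$ and $C'$ without common components \cite{H1,H2},
\begin{gather}
c_\tau(C)=\chi(C)+Q_\tau(C)+\wri_\tau(C)-2\delta(C),\qquad\delta(C)\ge0,\label{eqn:adj}\\
C\cdot C'=Q_\tau(C,C')+\ell_\tau(C,C')\ge0.\label{eqn:int}
\end{gather}
Thus $I-\ind=2\delta+(\mu^I_\tau-\mu_\tau-\wri_\tau)$. Each orbit, at each end, contributes a non-negative amount to the term in parentheses. If $I(C)=\ind(C)$, then $C$ is embedded, and each of its hyperbolic ends has multiplicity $1$ or doubly covers a negative hyperbolic orbit. If both orbit sets are generators, then $I(C)\equiv\ind(C)\pmod 2$.

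\item[(F4)] A current in a symplectization has $I\ge0$, with equality only for sums of trivial cylinders. A current with $I=1$ is a sum of trivial cylinders and one connected curve $v$ with $I(v)=\ind(v)=1$. Up to translation, there are finitely many such currents between two orbit sets, and the differential $\partial$ counts them \cite[Proposition 3.7, Lemma 5.10]{H3}.
\end{enumerate}

\subsection{Symmetric functions}

Let $e$ be a linear elliptic orbit. By \eqref{eqn:floer}, the functions
\[
z=\exp(2\pi(s+it)),\qquad \zeta=|z|^{-\epsilon}w
\]
are holomorphic coordinates on $\R\times N_e$. Consider a current in $\R\times N_e$ that has degree $m$ over an annulus in the $z$-plane. It is the zero set of a unique monic polynomial $F(z,\zeta)$ of degree $m$ in $\zeta$ with holomorphic coefficients. Equivalently, the elementary symmetric functions $\sigma_1,\ldots,\sigma_m$ of its $m$ values of $w$ satisfy
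\begin{equation}
\label{eqn:sym}
\partial_s\sigma_k=(-i\partial_t+2\pi k\epsilon)\sigma_k,\qquad k=1,\ldots,m.
\end{equation}
Conversely, every small solution of \eqref{eqn:sym} defines such a current. We call $m$ the \textbf{rank} of the equation.

The action bound gives $m\epsilon<1$, so the operator on the right is self-adjoint and invertible. A solution decays as $s\to-\infty$ exactly when the coefficients of $F$ extend over $z=0$. It decays as $s\to+\infty$ exactly when the non-leading coefficients extend over $z=\infty$ and vanish there.

\section{Index Calculations}
\label{sec:index}

In this section, we describe the currents of low ECH index. The hypotheses of Theorem~\ref{thm:main} are in force through Section~\ref{sec:map}.

\subsection{The index of a sum}

Choose $\tau$ so that $\mu_\tau(\gamma^k)$ equals $0$ at positive hyperbolic orbits, $-1$ at elliptic orbits, and $\pm k$ at negative hyperbolic orbits of $Y_\pm$. For curves $C,C'$ in $\widehat X$, set
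\[
B(C,C')=2Q_\tau(C,C')+\sum_\gamma m_\gamma m'_\gamma .
\]
The sum is over negative hyperbolic orbits, and $m_\gamma,m'_\gamma$ are the total multiplicities of $C,C'$ at $\gamma$. The definition of $I$ gives
\begin{equation}
\label{eqn:sum}
I\Big(\sum_ad_aC_a\Big)=\sum_ad_aI(C_a)+\sum_a\binom{d_a}{2}B(C_a,C_a)+\sum_{a<b}d_ad_bB(C_a,C_b).
\end{equation}

\begin{lemma}
\label{lemma:B}
Let $C$ and $C'$ be distinct, connected, simple curves in $\widehat X$. Then $B(C,C')\ge0$, with strict inequality if they have ends at a common elliptic orbit. If $C$ has genus $g$, has $n_h$ hyperbolic ends, and has total multiplicity $m_e$ at elliptic orbits, then
\begin{equation}
\label{eqn:self}
B(C,C)\ge\ind(C)+2g-2+n_h+2m_e .
\end{equation}
\end{lemma}

\begin{proof}
At a hyperbolic orbit, the difference of two strands is a decaying solution of \eqref{eqn:floer}. Its winding number in the coordinate $w$ is therefore non-positive at a positive end and non-negative at a negative end \cite{HWZ}. At a negative hyperbolic orbit, $\tau$ differs from this coordinate by half a turn. So such an orbit contributes at most $\frac12m_\gamma m'_\gamma$ to $\ell_\tau$ and at most $\frac12m_\gamma(m_\gamma-1)$ to $\wri_\tau$. A positive hyperbolic orbit contributes at most $0$ to each.

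The positive ends at an elliptic orbit close up to holomorphic discs through the origin of the $(z^{-1},\zeta)$-plane. Their contribution to $-\ell_\tau$ is the local intersection number, which is positive if both curves have ends there. The first assertion now follows from \eqref{eqn:int}.

Their contribution to $-\wri_\tau$ is the order of vanishing of the discriminant of $F$, which is at least the total multiplicity minus the number of ends. Let $n_e$ be the number of elliptic ends of $C$. By \eqref{eqn:adj},
\begin{align*}
2Q_\tau(C)&=\ind(C)-\chi(C)-\sum_\gamma m_\gamma+n_e-2\wri_\tau(C)+4\delta(C)\\
&\ge\ind(C)-\chi(C)-\sum_\gamma m_\gamma^2+2m_e-n_e .
\end{align*}
Substitute $-\chi(C)=2g-2+n_h+n_e$.
\end{proof}

\subsection{Currents of low index}

Among the simple curves in $\widehat X$ with $I=\ind=0$, we call a plane asymptotic to an embedded elliptic orbit an \textbf{elliptic plane}, and a cylinder with two hyperbolic ends a \textbf{hyperbolic cylinder}.

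\begin{prop}
\label{prop:structure}
Every current $\cC=\sum d_aC_a$ in $\widehat X$ has $I(\cC)\ge0$. Suppose that $I(\cC)=0$, or that $I(\cC)=1$ and both orbit sets are generators. Then:
\begin{enumerate}
\item $I(C_a)=\ind(C_a)$ for all $a$, and $\sum d_a\ind(C_a)=I(\cC)$;
\item no two of the $C_a$ have ends at the same elliptic orbit;
\item if $d_a\ge2$, then $C_a$ is an elliptic plane or a hyperbolic cylinder.
\end{enumerate}
\end{prop}

\begin{proof}
Since $n_h+2m_e\ge1$, the right side of \eqref{eqn:self} is negative only for an index $0$ plane with a hyperbolic end. If $d_a\ge2$, such a plane would be exceptional. Hence every term in \eqref{eqn:sum} is non-negative, and so is each difference $I(C_a)-\ind(C_a)$.

If $I(\cC)=0$, these differences and the terms involving $B$ all vanish. The same holds in the second case, because they are then all even. This gives (1) and (2). If $d_a\ge2$, then $\ind(C_a)=0$ and $2g+n_h+2m_e=2$, which gives (3).
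\end{proof}

\subsection{Ends at elliptic orbits}

\begin{lemma}
\label{lemma:ends}
Let $e$ be an elliptic orbit in $Y_+$.
\begin{enumerate}
\item A simple curve in $\widehat X$ with $I=\ind$ has at most one end at $e$. If this end has multiplicity $m\ge2$, then $\zeta$ is a local coordinate at the puncture.
\item Let $\cV$ be a current in $\R\times Y_+$ with $I=1$ and non-trivial component $v$. The negative ends of $v$ at $e$ are graphs of holomorphic functions $\zeta_1(z),\ldots,\zeta_k(z)$ with distinct values at $z=0$. These values are non-zero if $\cV$ contains $\R\times e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $n$ ends of a given sign at $e$. Let $m$ be their total multiplicity, and let $o$ be the order of vanishing of the discriminant of $F$ at $z=\infty$ or $z=0$. Their contribution to $I-\ind$ in (F3) is $o-(m-n)$ for positive ends and $o+(m-n)$ for negative ends, and it must vanish.

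Positive ends all pass through one point. So $o=m-n$ forces $n=1$ and, if $m\ge2$, forces $\zeta$ to vanish to first order. For negative ends we get $m=n$ and $o=0$, as claimed.

Finally, let $\R\times e$ have multiplicity $j>0$ in $\cV$. Then
\[
1=I(\cV)=I(\cV-j(\R\times e))+2j\,Q_\tau(v,\R\times e),
\]
so $Q_\tau(v,\R\times e)\le0$ by (F4). By \eqref{eqn:int}, $\ell_\tau(v,\R\times e)\ge0$. Every end of $v$ at $e$ contributes non-positively to this number, and one with $\zeta_i(0)=0$ would contribute negatively.
\end{proof}

\section{Degenerations in Cobordisms}
\label{sec:degen}

In this section, we show that $\Phi$ is well defined and determine how the one-dimensional moduli spaces can break.

\subsection{Multiply covered curves}

By (F4) and Proposition~\ref{prop:structure}, only the following multiple covers concern us. For a connected cover of genus $g$ and degree $d$, with $n_-$ negative ends and $b$ branch points counted with multiplicity, the index formula gives
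\begin{equation}
\label{eqn:covers}
\ind=\begin{cases}
b&\text{over a hyperbolic cylinder, or over $\R\times\gamma$ with $\gamma$ hyperbolic,}\\
2(g+n_--1)&\text{over $\R\times e$ with $e$ elliptic,}\\
2(g+d-1)&\text{over an elliptic plane.}
\end{cases}
\end{equation}
All of these numbers are non-negative. The next lemma is vacuous when $\lambda_+$ is $L$-reduced. Its proof is Taubes' argument for tori \cite{T}.

\begin{lemma}
\label{lemma:double}
For generic $J$, if both ends of a hyperbolic cylinder $Z$ are embedded negative hyperbolic orbits, then the unbranched double cover of $Z$ is regular.
\end{lemma}

\begin{proof}
There are countably many such $Z$ and they persist under perturbation of $J$, so it suffices to treat one. The normal operator of the cover splits as $D_Z\oplus D'$, where $D'$ has index $0$ and acts on sections that are odd under the deck transformation.

By (F1), $Z$ meets the interior of $X$. Changing $J$ near a point there, while keeping it fixed along $Z$, adds to $D_Z$ an arbitrary small antilinear term $K$ of order zero supported near that point \cite{T,W2}. Non-zero elements $\xi\in\ker D'$ and $\xi^*\in\ker(D')^*$ have isolated zeros, and $\langle K\xi,\xi^*\rangle$ is even under the deck transformation. So we can choose $K$ to make the integral of this function non-zero. A small multiple of $K$ then lowers $\dim\ker D'$. Thus invertibility of $D'$ is open and dense.
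\end{proof}

\subsection{Index zero}

\begin{prop}
\label{prop:finite}
The set $\cM^0_X(\bm\alpha,\bm\beta)$ is finite for all orbit sets $\bm\alpha$ and $\bm\beta$.
\end{prop}

\begin{proof}
It suffices to show that there are finitely many connected simple curves with $I=\ind=0$. Let a sequence of them converge to a building. Every level has $I=0$. By \eqref{eqn:covers} and (F2), there are no nodes and every component has index $0$.

Connectors over hyperbolic orbits are therefore unbranched. A connector over an elliptic orbit has genus $0$ and one negative end. If it lies in the top level, it also has one positive end by Lemma~\ref{lemma:ends}, so it is unbranched. By stability, the building has only one level. This level is simple, or else it is an unbranched cover of a hyperbolic cylinder, which by (F3) is as in Lemma~\ref{lemma:double}. In both cases it is regular, and hence isolated.
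\end{proof}

\subsection{Index one}

Fix generators $\bm\alpha$ and $\bm\beta$, and write $\cM=\cM^1_X(\bm\alpha,\bm\beta)$. By Proposition~\ref{prop:structure}, an element of $\cM$ has one component of index $1$. Its other components are rigid, and only elliptic planes can be repeated. We parametrize a repeated plane by disjoint copies of its domain. Then $\cM$ is a $1$-manifold.

\begin{defn}
A \textbf{broken curve} with intermediate orbit set $\bm\gamma$ consists of:
\begin{enumerate}
\item a current $\cV$ with $I=1$, taken up to translation, either in $\R\times Y_+$ from $\bm\alpha$ to $\bm\gamma$ or in $\R\times Y_-$ from $\bm\gamma$ to $\bm\beta$;
\item a curve $u$ in $\widehat X$ with $I=0$, from $\bm\gamma$ to $\bm\beta$ or from $\bm\alpha$ to $\bm\gamma$ respectively, each of whose components is simple or is an unbranched cover of a hyperbolic cylinder;
\item a \textbf{matching}, that is, an isomorphism between the asymptotic circles of $u$ and those of $\cV$ as covering spaces of the hyperbolic orbits in $\bm\gamma$.
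\end{enumerate}
We identify broken curves that differ by a reparametrization of $u$.
\end{defn}

A trivial cylinder over a hyperbolic orbit has multiplicity at most $1$ in $\cV$. By (F3), the matching then forces the covers in $u$ to be those of Lemma~\ref{lemma:double}. So $u$ is immersed and regular. There are finitely many broken curves, by (F4) and Proposition~\ref{prop:finite}.

\begin{prop}
\label{prop:compact}
A sequence in $\cM$ has a subsequence that converges either in $\cM$ or to a building without nodes whose top and bottom levels form a broken curve. Any levels between these two consist of connectors, which are branched only above elliptic ends of $u$ with multiplicity at least $2$.
\end{prop}

\begin{proof}
We may assume that the rigid components are constant and that the sequence converges to a building. One level has $I=1$ and the others have $I=0$. If the cobordism level has $I=1$, its orbit sets are $\bm\alpha$ and $\bm\beta$. So Proposition~\ref{prop:structure} applies to the cobordism level in all cases, and the building contains a simple component of index $1$. By \eqref{eqn:covers} and (F2), there are no nodes and all other components have index $0$.

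It follows that covers of elliptic planes have degree $1$, and that covers of hyperbolic cylinders and connectors over hyperbolic orbits are unbranched. A connector over an elliptic orbit $e$ has genus $0$ and one negative end. It is therefore unbranched if that end has multiplicity $1$.

At $e$, the curves in the sequence have either at most one end or only the ends of copies of a fixed plane. In both cases the connectors over $e$ in the top level are unbranched. By stability, neither the top level nor any level in $\R\times Y_-$ consists only of connectors. The proposition follows.
\end{proof}

\section{Gluing}
\label{sec:gluing}

In this section, we attach one end of $\cM$ to each broken curve. We take $\cV$ in $\R\times Y_+$. The other case is the same with the two levels exchanged, and it involves only hyperbolic orbits.

\subsection{Boundary values}

Let $v$ be the non-trivial component of $\cV$. Fix $R$ so large that $u\cap\{s\ge R-1\}$ and $\cV\cap\{s\le-R+1\}$ consist of half-cylinders very close to trivial ones. We use one neck for each positive end of $u$:
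\begin{itemize}
\item at a hyperbolic end, the neck equation is \eqref{eqn:floer} on the corresponding cover of the orbit;
\item at an elliptic end of multiplicity $m$, it is \eqref{eqn:sym} with rank $m$.
\end{itemize}
If $u$ has several ends at one elliptic orbit, they belong to copies of one plane, by Proposition~\ref{prop:structure} and Lemma~\ref{lemma:ends}. In that case we treat the trivial cylinders of $\cV$ over this orbit as separate cylinders of multiplicity $1$, and we pair the ends of $\cV$ with the planes in any way. Different pairings differ by an automorphism of $u$.

Together the neck equations read $\partial_s\psi=A\psi$, with $A$ self-adjoint and invertible. Let $\cH$ be the space of boundary values of class $W^{5/2,2}$. Let $\pi_\pm$ be the projections onto the positive and negative spectral subspaces $\cH_\pm$. Solutions with values in $\cH_\mp$ decay as $s\to\pm\infty$.

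Let $\cB$ be the space of holomorphic curves that are graphs of small $W^{3,2}$ normal sections over $u\cap\{s\le R\}$. Along the ends we take the $w$-plane as the normal direction.

Let $\cB'$ be the following product. One factor is the analogous space for $v\cap\{s\ge-R\}$, cut down by a \textbf{slice condition}: the section must be annihilated by a fixed compactly supported functional that is non-zero on the normal part of $\partial_s$. For each trivial cylinder in $\cV$, of multiplicity $j$, there is a further factor. It consists of the small decaying solutions on $\{s\ge-R\}$ of \eqref{eqn:floer} if $j=1$, and of \eqref{eqn:sym} with rank $j$ otherwise.

With the slice condition, the linearized operators on all of the complete curves are bijective. Their restrictions to the truncated curves are then surjective, so $\cB$ and $\cB'$ are Hilbert manifolds. Restricting to the boundary, and taking symmetric functions at elliptic necks, gives smooth maps
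\[
r\colon\cB\to\cH,\qquad r'\colon\cB'\to\cH .
\]
The maps $\pi_+r$ and $\pi_-r'$ vanish at the base points $u$ and $\cV$.

\begin{lemma}
\label{lemma:iso}
The derivatives of $\pi_+r\colon\cB\to\cH_+$ and $\pi_-r'\colon\cB'\to\cH_-$ at the base points are isomorphisms.
\end{lemma}

\begin{proof}
First consider the version of $r$ that records the boundary value of each end separately, without taking symmetric functions. Let $D$ be the linearized operator of $u$. A tangent vector killed by $\pi_+dr$ extends to a decaying solution of $D\xi=0$, so it is zero. Given $f$ in the positive subspace, let $\xi_1$ be $\exp((s-R)A)f$, cut off in the interior of $[R-1,R]$. Extend $D\xi_1$ by zero, and solve $D\xi_2=D\xi_1$ on the complete curve. Then $\pi_+\xi_2(R)=0$, so $\xi_1-\xi_2$ is a tangent vector that maps to $f$. The same argument applies to each factor of $\cB'$.

It remains to consider an elliptic neck of rank $m\ge2$. We claim that the derivative of the passage to symmetric functions is an isomorphism that identifies the subspaces of decaying boundary values. It then identifies the quotients by these subspaces, and the lemma follows.

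The end of $u$ closes up to a disc $E=\{F=0\}$ in the $(z^{-1},\zeta)$-plane. By Lemma~\ref{lemma:ends}(1), the functions $z^{-1}$ and $\partial_\zeta F$ on $E$ vanish only at the origin, to orders $m$ and $m-1$. A variation $\dot\zeta$ along $\partial E$ changes $F$ by the polynomial $\dot F$ of degree less than $m$ that satisfies
\[
\dot F=-\dot\zeta\,\partial_\zeta F\quad\text{on }\partial E .
\]
This correspondence is an isomorphism, by Lagrange interpolation. The variation $\dot\zeta$ is decaying when it extends holomorphically to $E$ and vanishes at the origin. This holds exactly when $\dot\zeta\,\partial_\zeta F$ is $z^{-1}$ times a holomorphic function on $E$. By Weierstrass division, this in turn holds exactly when the coefficients of $\dot F$ extend and vanish at $z=\infty$.

At the negative end of $\cV$ we have $F=\zeta^j\prod_i(\zeta-\zeta_i(z))$. By Lemma~\ref{lemma:ends}(2), the factors are pairwise coprime at every point of the disc $|z|\le\exp(-2\pi R)$, including $z=0$. The derivative of multiplication of monic polynomials is therefore an invertible matrix that depends holomorphically on $z$ in this disc. This matrix and its inverse preserve the loops that extend holomorphically over the disc.
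\end{proof}

\subsection{The gluing theorem}

\begin{thm}
\label{thm:gluing}
For each broken curve there is a properly embedded ray $\{\cC_T\}_{T\ge T_0}$ in $\cM$ converging to it. Every sequence in $\cM$ that converges to the broken curve, in the sense of Proposition~\ref{prop:compact}, eventually lies on this ray.
\end{thm}

\begin{proof}
Take $b\in\cB$ and $b'\in\cB'$, and translate $b'$ upward by $2R+T$. The neck equation on $[R,R+T]$ has a solution with boundary values $r(b)$ and $r'(b')$ if and only if
\begin{equation}
\label{eqn:glue}
\pi_+r(b)=\exp(-TA)\,\pi_+r'(b'),\qquad \pi_-r'(b')=\exp(TA)\,\pi_-r(b).
\end{equation}
The solution is then
\[
\psi(R+s)=\exp(sA)\,\pi_-r(b)+\exp((s-T)A)\,\pi_+r'(b'),
\]
which is small uniformly in $T$ and so stays in the solid tori $N_\gamma$.

The right sides of \eqref{eqn:glue} tend to $0$ in $C^1$ as $T\to\infty$. By Lemma~\ref{lemma:iso} and the inverse function theorem, for all large $T$ there is exactly one solution $(b,b')$ in a fixed neighborhood of the base point. It depends continuously on $T$ and tends to the base point.

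The three pieces form a holomorphic current $\cC_T$. Its ECH index is $1$ by additivity, so it lies in $\cM$, and it converges to the given broken curve. The map $T\mapsto\cC_T$ is continuous as a family of currents, hence continuous into $\cM$ by Proposition~\ref{prop:compact}. It is injective because the slice condition determines $T$.

Now take a curve far out in a sequence that converges to the broken curve. Choose $T$ by the slice condition, and cut the curve at $s=R$ and $s=R+T$. The outer pieces lie in $\cB$ and $\cB'$, close to the base points. The middle piece lies over the solid tori and has one part for each end of $u$. At a hyperbolic end this part is an annulus on which $s+it$ is an unbranched covering, so it solves \eqref{eqn:floer}. At an elliptic end it is a current of degree $m$, so it solves \eqref{eqn:sym}. Hence \eqref{eqn:glue} holds, and the curve is $\cC_T$.
\end{proof}

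\section{The Cobordism Map}
\label{sec:map}

In this section, we count the broken curves. The cancellation at hyperbolic orbits is the one used by Hutchings--Taubes \cite{HT1}, adjusted for multiply covered cylinders.

\subsection{Canceling degenerations}

\begin{lemma}
\label{lemma:parity}
Fix $\cV$ and a current $\cC$ in $\widehat X$ with $I=0$ that meet along $\bm\gamma$. The number of broken curves with these underlying currents is $1$ if $\bm\gamma$ is a generator, and is even otherwise.
\end{lemma}

\begin{proof}
If $\bm\gamma$ is a generator, then no hyperbolic cylinder is repeated in $\cC$, and both $u$ and the matching are unique.

Otherwise, fix a curve $u$ that represents $\cC$ and admits a matching. Let $G$ be the automorphism group of the covering space formed by its asymptotic circles over the hyperbolic orbits in $\bm\gamma$. This group acts freely and transitively on the matchings. The circles have degree $1$ or $2$, and some orbit has total degree at least $2$, so $|G|$ is even.

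Let $K$ be the automorphism group of the part of $u$ that covers hyperbolic cylinders. Then $u$ accounts for $|G|/|K|$ broken curves. If $K$ is trivial, we are done. If not, it contains a deck transformation of a double cover or a transposition of two components, so $|K|$ is even.

A repeated cylinder has both ends at $\bm\gamma$, because $\bm\alpha$ and $\bm\beta$ are generators. Label the two ends of each such cylinder as first and second. The group $K$ acts faithfully on the circles over the first ends, and separately on those over the second ends. Thus $K\times K$ embeds in $G$, and $|G|/|K|$ is a multiple of $|K|$.
\end{proof}

\subsection{The chain map equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\Phi$ is well defined by Proposition~\ref{prop:finite}. Remove from $\cM$ the interiors of the finitely many rays of Theorem~\ref{thm:gluing}. By Proposition~\ref{prop:compact}, what remains is a compact $1$-manifold, with one boundary point for each broken curve. So the number of broken curves is even. By Lemma~\ref{lemma:parity}, this number is congruent mod $2$ to the coefficient of $\bm\beta$ in $(\Phi\circ\partial+\partial\circ\Phi)(\bm\alpha)$.
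\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), use Proposition~\ref{prop:perturb} to make $\lambda_+$ $L$-reduced and $\lambda_-$ $L$-supersimple. For (2), Proposition~\ref{prop:structure} excludes curves with $I(u_0)<0$, so there are no ECH buildings. It also shows that the currents counted by $\Phi$ are exactly the curves with $I=\ind=0$.
\end{proof}

\section{The Counterexample}
\label{sec:counter}

In this section, we prove Theorem~\ref{thm:counter}. We take $L=9/2$. The target complex is generated by the empty set, so a chain map is a map that vanishes on the image of $\partial$.

\subsection{The domain}

Let $f\colon[0,b]\to\R$ be smooth, with $f(0)=1$, $f(b)=0$, $f'(0)=\frac25$, $f''<0$ on $[0,\frac1{10})$, and $f'=-\frac1{10}$ on $[\frac1{10},b]$. On $\C^2$ with coordinates $(w_0,w)$, set $t=\arg(w_0)/2\pi$, $\rho=\pi|w|^2$, and $\phi=\arg w$.

For $H=f(\rho)$, the domain $\{\pi|w_0|^2\le H\}$ is star-shaped. The circle $w_0=0$ in its boundary is a Reeb orbit of action $b>L$. Away from this circle the contact form is $H\,dt+\frac12(x\,dy-y\,dx)$. The \textbf{period} of any other orbit is its degree in $t$. These orbits are the circle $\gamma=\{w=0\}$, with rotation number $-\frac25$, and the orbits on the tori where $f'$ is rational. The ratio of action to period is $f-\rho f'\in[1,1.05]$. So an orbit set has action less than $L$ exactly when its total period is at most $4$, and only the tori $f'=\frac13,\frac14,0$ matter.

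Let $\kappa_1$ and $\kappa_3$ be narrow bump functions equal to $1$ near the tori $f'=0$ and $f'=\frac13$. For small $\delta>0$, deform $H$ to
\begin{equation}
\label{eqn:H}
f(\rho)+\delta\kappa_1(\rho)\cos\phi+\delta\kappa_3(\rho)\cos(6\phi+4\pi t),
\end{equation}
adding the two terms in turn. These are standard Morse--Bott perturbations \cite{B}. The first torus leaves orbits $h_1,e_1$ of period $1$, and the second leaves orbits $h,h',e,e'$ of period $3$. The letter $h$ marks a minimum of the cosine and the letter $e$ a maximum.

Next, make $\gamma$ linear and negative hyperbolic by Lemma~\ref{lemma:local} with $S=\{1,3\}$. The linearized flow is first moved to rotation number $-\frac12$ and then to the hyperbolic model, so $\gamma$ and $\gamma^3$ stay non-degenerate. Make the other six named orbits linear and hyperbolic by the same lemma with $S=\{1\}$.

Each remaining embedded orbit of action less than $L$ has even period, or has period $3$ and lies near $f'=0$. Make the form $L$-supersimple by the procedure of Appendix~\ref{sec:perturb}, which creates short orbits only near covers of these. Let $X$ be the resulting domain.

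Let $V_3\subset V_1$ be the solid tori around $\gamma$ bounded by $f'=\frac3{10}$ and $f'=-\frac1{20}$. The form never changes near their boundaries. From the time they appear, the following orbits stay non-degenerate throughout the deformation.
\begin{itemize}
\item The orbits of period $1$ are exactly $\gamma,h_1,e_1$, in increasing order of action.
\item The orbits of period $3$ in $V_3$ are exactly $\gamma^3,h,h',e,e'$, with
\[
\cA(\gamma^3)<\cA(h)=\cA(h')<\cA(e)=\cA(e').
\]
\end{itemize}

\subsection{Indices}

In this section $\tau$ is the trivialization given by the global coordinate $w$. Then $c_\tau$ is the total period of the positive ends minus that of the negative ends. For an orbit $x$ of period $p$, set $|x|=\mu_\tau(x)+2p-1$. We have $\mu_\tau(\gamma^k)=-k$, and the following values:
\[
\begin{array}{c|cccccc}
x&\gamma&\gamma^3&h_1&e_1&h,h'&e,e'\\ \hline
\mu_\tau(x)&-1&-3&0&1&-2&-1\\
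|x|&0&2&1&2&3&4
\end{array}
\]
A curve with $k$ components, total genus $g$, and $n_+\ge k$ positive ends has
\begin{equation}
\label{eqn:degree}
\ind=\sum_{\text{positive ends}}|x|-\sum_{\text{negative ends}}|x|+2(g+n_+-k).
\end{equation}

We write orbit sets as products. For a generator $\bm\beta$, let $|\bm\beta|$ be the sum of $|x|$ over its orbits. The ECH index of a curve from $\bm\alpha$ to $\bm\beta$ is a difference $I(\bm\alpha)-I(\bm\beta)$, in which $Q_\tau$ is given by linking numbers in $S^3$. The orbit $e$ has writhe $-2$ and linking number $-1$ with $\gamma$, while $h_1$ has linking number $0$ with both. Hence
\begin{equation}
\label{eqn:gradings}
I(\gamma^m)=-\binom m2,\qquad I(e)=0,\qquad I(e\gamma)=-2,\qquad I(h_1)=I(h_1\gamma)=I(h_1e)=1 .
\end{equation}

\subsection{Cylinders and planes}

\begin{lemma}
\label{lemma:confine}
Let $V$ be $V_1$ or $V_3$. Throughout the deformation, a holomorphic cylinder between two orbits in $V$ of equal period is contained in $\R\times V$.
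\end{lemma}

\begin{proof}
Move $\partial V$ slightly so that the cylinder is transverse to it. The part of the cylinder outside $V$ is compact, so its boundary is null-homologous in the solid torus complementary to $V$. This boundary is also null-homologous in $V$, since the periods agree. It is therefore zero in $H_1(\partial V)$. As $\lambda|_{\partial V}$ is closed, the outer part has zero $d\lambda$-area. So it is empty.
\end{proof}

\begin{lemma}
\label{lemma:cylinders}
Up to translation, there is an odd number of cylinders from $h_1$ to $\gamma$, from $e$ to each of $h$ and $h'$, and from each of $h$ and $h'$ to $\gamma^3$.
\end{lemma}

\begin{proof}
These cylinders are simple, have index $1$, and stay in $V_1$ or $V_3$. No orbit is contractible there, so they can only break along orbits of the same period and intermediate action. There are none. The counts mod $2$ are therefore independent of $J$ and constant along the deformation.

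We compute just after the relevant term of \eqref{eqn:H} is added, with $J$ given on the whole solid torus by the formulas of Section~\ref{subsec:J}. The cylinders are then the solutions of \eqref{eqn:floer}. Use the coordinate $w$ for period $1$ and the coordinate $\exp(2\pi it/3)w$ for period $3$. The Hamiltonian becomes independent of $t$, namely
\[
f+\delta\kappa_1\cos\phi\qquad\text{or}\qquad f-\rho/3+\delta\kappa_3\cos6\phi .
\]

The solutions are regular by the second part of (F1), so they form a $1$-manifold. Hence $\partial_tw$ is a constant multiple of $\partial_sw$, and periodicity in $t$ forces the constant to be $0$. The solutions are thus gradient lines. Each saddle is joined to the origin by one radial line, and to each neighboring maximum by one line. In period $3$, the six saddles alternate between $h$ and $h'$.
\end{proof}

\begin{lemma}
\label{lemma:plane}
Exactly one plane $P$ in $\widehat X$ is asymptotic to $\gamma$, and $\partial h_1=\gamma+\varnothing$.
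\end{lemma}

\begin{proof}
Two distinct such planes would have $Q_\tau=0$ and $\ell_\tau\le\lfloor\mu_\tau(\gamma)/2\rfloor=-1$, contrary to \eqref{eqn:int}. The planes cannot break during the deformation, because $\gamma$ has the least action, so their number mod $2$ is constant. At the start we can choose $J$ to make $\{w=0\}$ holomorphic, and this plane is regular by (F1). So $P$ exists.

By Lemma~\ref{lemma:cylinders} and the action bound, $\partial h_1=\gamma+n\cdot\varnothing$ for some $n\in\Z/2\Z$. Theorem~\ref{thm:main} applies with $3/2$ in place of $L$, since no orbit has action less than $3/4$. As $\Phi(\gamma)=\Phi(\varnothing)=\varnothing$, it gives $n=1$.
\end{proof}

\subsection{The evaluation map}

The leading coefficient of a negative end at $\gamma^3$ lies in the two-dimensional asymptotic eigenspace with winding number $-1$. Translation rescales it, and a change of asymptotic marker rotates it by a third of a turn. Let $\mathbb S$ be the circle of rays in this eigenspace modulo these rotations. A non-zero coefficient determines a point of $\mathbb S$, the \textbf{direction} of the end. In multiplicity $3$, an asymptotic restriction prescribes a direction $\theta$.

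For generic $\theta$, let $N(\theta)$ be the number mod $2$ of cylinders from $e$ to $\gamma^3$ with direction $\theta$, up to translation.

\begin{lemma}
\label{lemma:wall}
There are open arcs in $\mathbb S$ on which $N$ takes different values.
\end{lemma}

\begin{proof}
Consider a cylinder from $e$, $h$, or $h'$ to $\gamma^3$ whose negative end has winding number $q\ge-1$. Its intersection number with $\R\times\gamma$ is $-1-q$. So $q=-1$, and its direction is defined.

Suppose that a cylinder from $h$ and a cylinder from $h'$ had the same direction. Translate one of them so that the leading coefficients agree. The linking number of their negative ends is a sum of three winding numbers of differences of strands. Each is at least $-1$ and one is at least $0$, so the sum is at least $-2$. The orbits $h$ and $h'$ have linking number $-3$. The two cylinders would then have negative intersection number, which is impossible.

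By Lemma~\ref{lemma:confine} and the usual gluing of regular cylinders, the cylinders from $e$ to $\gamma^3$, up to translation, form the interior of a compact $1$-manifold. Its boundary points are the cylinders broken at $h$ or $h'$. The direction extends continuously to the boundary as the direction of the lower level.

By Lemma~\ref{lemma:cylinders}, an odd number of boundary points are broken at $h$. Their directions differ from those of the points broken at $h'$. So some point of $\mathbb S$ is the direction of an odd number of boundary points, and $N$ changes across it.
\end{proof}

\subsection{The count of buildings}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
(1) We compute $\partial(h_1\gamma)$. By \eqref{eqn:gradings} and Lemma~\ref{lemma:plane}, the planes at $h_1$ together with $\R\times\gamma$ contribute $\gamma$. The cylinders from $h_1$ to $\gamma$ do not lead to a generator, and no index $1$ curve has $\gamma$ as its only positive end.

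Any other term $\bm\beta$ comes from a connected curve with two positive ends, so $|\bm\beta|\ge2$ by \eqref{eqn:degree}. Then $\bm\beta$ bounds no index $0$ curve in $\widehat X$. It bounds no ECH building either, as its period is at most $2$. Therefore
\[
\Phi_{\mathbf c}(\partial(h_1\gamma))=\Phi_{\mathbf c}(\gamma)=\varnothing\ne0 .
\]

(2) Since periods are at most $4$, an ECH building has a single distinguished orbit, of period $1$ and multiplicity $3$ or $4$. Suppose the multiplicity is $3$. The positive ends of $u_0$ all have period $1$, and $\ind(u_0)=0$. By \eqref{eqn:degree} and Lemma~\ref{lemma:plane}, $u_0$ consists of three copies of $P$. So these buildings correspond to the index $2$ curves $u$ that start at a generator $\bm\beta$ with $I(\bm\beta)=0$ and have a single negative end, at $\gamma^3$, with direction $\theta$.

For $\bm\beta=e$, these curves are the cylinders counted by $N(\theta)$. By Lemma~\ref{lemma:wall}, we can choose generic $\theta$ and $\theta'$ with $N(\theta)\ne N(\theta')$. We also make them differ from the countably many directions of simple index $1$ curves. Let $\mathbf c$ and $\mathbf c'$ prescribe these directions in multiplicity $3$ and agree otherwise. Then $\Psi=\Phi_{\mathbf c}-\Phi_{\mathbf c'}$ satisfies $\Psi(e)\ne0$.

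(3) By \eqref{eqn:degree}, a curve $u$ as above exists only if $|\bm\beta|\le4$. If $|\bm\beta|=4$, each of its components has genus $0$ and one positive end. We sort the terms $\bm\beta$ of $\partial(h_1e)$ by the positive ends of the non-trivial component.
\begin{itemize}
\item \emph{Only $h_1$.} By \eqref{eqn:gradings} and Lemma~\ref{lemma:plane}, these terms add up to $e$.
\item \emph{Both $h_1$ and $e$.} Then $|\bm\beta|\ge6$ by \eqref{eqn:degree}, so $\Psi(\bm\beta)=0$.
\item \emph{Only $e$.} Then $\bm\beta=h_1\bm\beta'$ with $|\bm\beta'|\ge3$, so $|\bm\beta|\ge4$. If $u$ exists, its component at $h_1$ has no other positive end, and too little action to carry the end at $\gamma^3$. This component is therefore a plane of index $1$. The component that carries the end at $\gamma^3$ then has index $1$, so its direction is neither $\theta$ nor $\theta'$. Thus $\Psi(\bm\beta)=0$.
\end{itemize}
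Hence $\Psi(\partial(h_1e))=\Psi(e)\ne0$.
\end{proof}

\begin{rmk}
The argument in \cite[Section 8.2]{R} assumes that when a family containing an $n$-fold plane breaks, the cobordism level still has ECH index $-\binom n2$. In our example, a family of planes asymptotic to $h_1$ breaks into a cylinder from $h_1$ to $\gamma$ and a copy of $P$. This turns $3P$ into $4P$.
\end{rmk}

\numberwithin{equation}{section}
\numberwithin{thm}{section}

\appendix
\section{Perturbations of the Contact Form}
\label{sec:perturb}

This appendix proves Proposition~\ref{prop:perturb}, following the elimination scheme of \cite[Theorem 2.5.2]{CGH}.

\begin{lemma}
\label{lemma:local}
Let $\gamma$ be an embedded Reeb orbit of $\lambda$ with tubular coordinates $(t,w)$. Let $f_a$, $a\in[0,1]$, be a smooth family of functions near $\gamma$ with $f_0=1$ and $f_a=1+O(|w|^2)$. Let $S$ be a finite set of positive integers such that $\gamma^k$ is non-degenerate for $f_a\lambda$ for all $a$ and all $k\in S$. Then there are a neighborhood $U$ of $\gamma$ and families $\tilde f_a$ such that:
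\begin{enumerate}
\item $\tilde f_0=1$, and $\tilde f_a=f_a$ near $\gamma$;
\item $\tilde f_a-1$ is arbitrarily $C^1$-small and is supported arbitrarily close to $\gamma$;
\item for $k\in S$, the only Reeb orbit of $\tilde f_a\lambda$ in $U$ with degree $k$ in $t$ is $\gamma^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\kappa\colon\R\to[0,1]$ equal to $1$ near $-\infty$ and to $0$ on $[\log\delta,\infty)$, with $|\kappa'|\le\delta$. Set $\tilde f_a=f_{a\kappa(\log|w|)}$. Then $d\tilde f_a=O(|w|)$ uniformly, which gives (1) and (2) for small $\delta$. Let $\dot w=M_a(t)w$ be the linearized Reeb flow of $f_a\lambda$. The Reeb trajectories of $\tilde f_a\lambda$ satisfy
\[
\dot w=M_{a\kappa(\log|w|)}(t)\,w+O(\delta|w|+|w|^2).
\]

If (3) failed, there would be $\delta_\nu\to0$ and non-zero $k$-periodic solutions $w_\nu\to0$, for some $k\in S$. The oscillation of $\log|w_\nu|$ is bounded, so that of $\kappa(\log|w_\nu|)$ tends to $0$. A subsequence of $w_\nu/\max|w_\nu|$ then converges to a non-zero $k$-periodic solution of $\dot w=M_aw$ for some $a$. This contradicts non-degeneracy.
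\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
We first make one non-degenerate embedded orbit $\gamma$ linear. Choose a model from Definition~\ref{defn:linear} with the same action. If $\gamma$ has even Conley--Zehnder index, take the positive hyperbolic model. If the index is odd, take the elliptic model with $\epsilon$ irrational or the negative hyperbolic model, according to the assertion being proved.

A change of framing shifts the index by any even number. So the contact neighborhood theorem gives a local contactomorphism from $\gamma$ to the model that preserves both the parametrization and the index. The model form pulls back to $f_1\lambda$ with $f_1=1+O(|w|^2)$.

Non-degenerate linear Hamiltonian flows with the same index are homotopic through such flows \cite{SZ}. Among functions $f=1+O(|w|^2)$, the linearized vector field of $f\lambda$ depends affinely and bijectively on the normal Hessian of $f$. Hence $f_1$ is the end of a family as in Lemma~\ref{lemma:local} with $S=\{1\}$, and that lemma makes $\gamma$ linear.

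Now let $a_0>0$ be less than the action of every orbit of every form $f\lambda$ with $f$ $C^1$-close to $1$. Suppose that all embedded orbits of action at most $\ell$ are linear and of the desired type, where $a_0\le\ell<L$. This holds vacuously for $\ell=a_0$. Call an orbit short if its action is less than $\min(\ell+a_0,L)$.

By a $C^\infty$-small perturbation supported near the other orbits of action at most $L$, make those orbits non-degenerate, with no action equal to $\ell+a_0$ or $L$. Apply the construction above to each of the finitely many short embedded orbits that are not yet as desired. The Reeb field changes by an arbitrarily $C^0$-small amount, so any new short orbit would be close to a short cover of a modified orbit. A modified orbit has action greater than $\ell$, so its only short cover is itself. Lemma~\ref{lemma:local}(3) therefore shows that no short orbit is created.

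We may thus increase $\ell$ by $a_0/2$. After finitely many steps, all embedded orbits of action less than $L$ are as desired.
\end{proof}

\begin{thebibliography}{BEHWZ}

\bibitem[BH1]{BH1} E.~Bao and K.~Honda, \emph{Definition of cylindrical contact homology in dimension three}, J. Topol. \textbf{11} (2018); arXiv:1412.0276.

\bibitem[BH2]{BH2} E.~Bao and K.~Honda, \emph{Semi-global Kuranishi charts and the definition of contact homology}, Adv. Math. \textbf{414} (2023); arXiv:1512.00580.

\bibitem[B]{B} F.~Bourgeois, \emph{A Morse--Bott approach to contact homology}, Ph.D. thesis, Stanford University, 2002.

\bibitem[BEHWZ]{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki, and E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. \textbf{7} (2003).

\bibitem[C]{C} G.~Chen, \emph{On cobordism maps on periodic Floer homology}, Algebr. Geom. Topol. \textbf{21} (2021); arXiv:1709.04270.

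\bibitem[CGH]{CGH} V.~Colin, P.~Ghiggini, and K.~Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology via open book decompositions I}, arXiv:1208.1074.

\bibitem[DS]{DS} S.~Donaldson and I.~Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology \textbf{42} (2003).

\bibitem[D]{D} D.~Dragnev, \emph{Fredholm theory and transversality for noncompact pseudoholomorphic maps in symplectizations}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem[G]{G} C.~Gerig, \emph{Taming the pseudoholomorphic beasts in $\R\times(S^1\times S^2)$}, Geom. Topol. \textbf{24} (2020); arXiv:1711.02069.

\bibitem[HWZ]{HWZ} H.~Hofer, K.~Wysocki, and E.~Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[H1]{H1} M.~Hutchings, \emph{An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. \textbf{4} (2002).

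\bibitem[H2]{H2} M.~Hutchings, \emph{The embedded contact homology index revisited}, CRM Proc. Lecture Notes \textbf{49} (2009); arXiv:0805.1240.

\bibitem[H3]{H3} M.~Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. \textbf{26} (2014); arXiv:1303.5789.

\bibitem[H4]{H4} M.~Hutchings, \emph{Beyond ECH capacities}, Geom. Topol. \textbf{20} (2016); arXiv:1409.1352.

\bibitem[HT1]{HT1} M.~Hutchings and C.~H.~Taubes, \emph{Gluing pseudoholomorphic curves along branched covered cylinders I}, J. Symplectic Geom. \textbf{5} (2007).

\bibitem[HT2]{HT2} M.~Hutchings and C.~H.~Taubes, \emph{Gluing pseudoholomorphic curves along branched covered cylinders II}, J. Symplectic Geom. \textbf{7} (2009).

\bibitem[HT3]{HT3} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013).

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

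\bibitem[R]{R} J.~Rooney, \emph{Cobordism maps in embedded contact homology}, arXiv:1912.01048.

\bibitem[SZ]{SZ} D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem[T]{T} C.~H.~Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension $4$}, J. Differential Geom. \textbf{44} (1996).

\bibitem[W1]{W1} C.~Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[W2]{W2} C.~Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. \textbf{198} (2023).

\end{thebibliography}

\end{document}
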